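\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\G}{\widehat G}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}

\title{\bf Autocorrelation of Twisted $L$-functions over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We evaluate the shifted moments of all orders for twists of tamely ramified Galois representations of $\Fq(T)$ by characters of a fixed order. The field $\Fq$ is fixed, and large in terms of that order and the degree of the product. The conductors may be squarefree or irreducible. The results agree, with a power saving, with the conjectures of Conrey, Farmer, Keating, Rubinstein and Snaith, and with the ratios conjecture when the denominators stay off the critical line. In particular we obtain all moments for the quadratic twists of an elliptic curve, and simultaneous non-vanishing for a positive proportion of the prime twists of several curves. The proof rests on the fact that autocorrelation functions of random matrix polynomials are characters of a dual group.
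\end{abstract}

\section{Introduction}

Random matrix theory predicts the moments of a family of $L$-functions from its symmetry type. Keating and Snaith \cite{KS} found the leading terms in this way. Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS2} conjectured complete formulae, which parallel their exact evaluation \cite{CFKRS1} of averages over $U(N)$, $USp(2N)$ and $O(2N)$, and these were extended to ratios in \cite{CFZ}. A standard example with orthogonal symmetry is the family of quadratic twists of an elliptic curve. Over $\mathbb Q$ its first two moments are known; see \cite{Li}. Over $\Fq(T)$, Katz \cite{Katz2} treated the limit $q\to\infty$. For fixed $q$, Bui, Florea, Keating and Roditty-Gershon \cite{BFKR} found the first moment and the leading term of the second, and posed the mixed moment of two curves as a problem.

More recently, Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW} obtained every moment of quadratic Dirichlet $L$-functions for large fixed $q$, using the homology of braid groups. Wang \cite{Wang} treated ratios in that family, and an extension to characters of higher order has been announced (see \cite[\S1.3]{DIPP}). These results concern twists of the trivial representation. For twists of elliptic curves, homological stability has been used to study Selmer groups \cite{EL,LL}, but this does not give the moments of $L$-values.

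Here we treat arbitrary products of twists of tame representations. Let $q\equiv1\pmod r$, let $\chi$ be a character of $\Fq^*$ of order $r\ge2$, and for monic $d,f$ put $\chi_d(f)=\chi(\prod_{f(x)=0}d(x))$. Fix a squarefree $Q$ and a class $d_0$ prime to $Q$. We write $\langle\cdot\rangle$ for the average over either of the families
\[
\mathcal H_n=\{d\text{ monic, squarefree},\ \deg d=n,\ d\equiv d_0\bmod Q\},\qquad
\mathcal P_n=\{d\in\mathcal H_n\text{ irreducible}\}.
\]
Identify $\overline{\mathbb Q}_\ell$ with $\C$. By a \emph{representation} we mean a lisse sheaf $F$ on $\mathbb U=\mathbb A^1\setminus\{Q=0\}$ which is geometrically irreducible, everywhere tame and pure of weight $0$. In the variable $w=q^{1/2-s}$, the complete $L$-function of its twist is
\[
L(F\otimes\chi_d,w)=\det(1-w\Theta_d),\qquad \Theta_d=\text{Frobenius on }H^1(\mathbb P^1_{\overline{\mathbb F}_q},j_*(F\otimes\chi_d))(\tfrac12).
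\]
Its degree is $N=n\operatorname{rank}F+O(1)$, its zeros lie on $|w|=1$ \cite{Del}, and
\begin{equation}\label{fe}
L(F\otimes\chi_d,w)=\varepsilon\,w^NL(F^\vee\otimes\chi_d^{-1},1/w),\qquad \varepsilon=\det(-\Theta_d).
\end{equation}
For representations $F_j$, $F'_l$ and signs $e_j,e'_l=\pm1$ we calculate the average of
\[
\mathcal R_d(w;y)=\prod_{j=1}^kL(F_j\otimes\chi_d^{e_j},w_j)\Big/\prod_{l=1}^{k'}L(F'_l\otimes\chi_d^{e'_l},y_l).
\]
We write $m_j,N_j,\varepsilon_j$ for the rank, degree and root number belonging to $F_j$.

The prediction is as follows. The Euler factors $\mathcal R_v$ of $\mathcal R_d$ at the places $v\mid Q\infty$ are constant on the family. For $P\nmid Q$ let $\mathcal R_P(u)$ be the Euler factor when $\chi_d(P)=u$. Put $\theta_P=1/(|P|+1)$ for $\mathcal H_n$ and $\theta_P=0$ for $\mathcal P_n$, and
\begin{equation}\label{euler}
A(w;y)=\prod_{v\mid Q\infty}\mathcal R_v\prod_{P\nmid Q}\Big(\theta_P+\frac{1-\theta_P}{r}\sum_{u^r=1}\mathcal R_P(u)\Big).
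\end{equation}
This is continued meromorphically in Section \ref{near}. For $J\subset\{1,\dots,k\}$, obtain $A_J$ from $A$ by replacing $(F_j,e_j,w_j)$ with $(F_j^\vee,-e_j,1/w_j)$ for $j\in J$, and put $\varepsilon_J=\prod_{j\in J}\varepsilon_j$. Let $\zeta$ be a primitive $r$-th root of unity. Call $J$ \emph{admissible} if $\prod_{j\in J}(-\zeta)^{e_jm_j}$ equals $1$ in the case of $\mathcal H_n$, or $\pm1$ in the case of $\mathcal P_n$. When $r=2$ every $J$ is admissible. We shall see that $\varepsilon_J$ is constant on the family for admissible $J$. The recipe of \cite{CFKRS2,CFZ} gives
\begin{equation}\label{main}
\mathcal M_n(w;y)=\sum_{J\text{ admissible}}\varepsilon_J\Big(\prod_{j\in J}w_j^{N_j}\Big)A_J(w;y).
\end{equation}

\begin{theorem}\label{thm}
There are $q_0$ and $c>0$, depending only on $r$ and $m_1,\dots,m_k$, such that the following hold for $q\ge q_0$, for either family, and for large $n$. The function $\mathcal M_n$ is holomorphic for $q^{-1/6}<|w_j|<q^{1/6}$, $|y_l|<1$. Uniformly for $|\log|w_j||\le1/n$:

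{\rm(i)} The coefficient in $\langle\mathcal R_d\rangle-\mathcal M_n$ of each monomial in $y$ of degree at most $cn$ is $O(q^{-cn})$. In particular, when there are no denominators,
\[
\Big\langle\prod_{j=1}^kL(F_j\otimes\chi_d^{e_j},w_j)\Big\rangle=\mathcal M_n(w)+O(q^{-cn}).
\]

{\rm(ii)} For fixed $0<y_0<1$ and $|y_l|\le y_0$, we have $\langle\mathcal R_d\rangle=\mathcal M_n+O(q^{-cn/2}+y_0^{cn/3})$.
\end{theorem}

Implied constants may depend on $q$, $Q$, $y_0$ and the representations. In characteristic at least $5$, an elliptic curve with non-constant $j$-invariant gives a symplectically self-dual representation of rank $2$, once $Q$ contains its finite bad primes. Its central value is at $w=1$.

\begin{corollary}\label{cor}
Let $\mathcal E_1,\dots,\mathcal E_t$ be such curves, no two isogenous over $\overline{\mathbb F}_q(T)$. Let $r=2$, take either family, and let $n\to\infty$ through values for which all $t$ root numbers are $+1$.

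{\rm(i)} If $q\ge q_0(k_1,\dots,k_t)$, then $\langle\prod_\alpha L(\mathcal E_\alpha\otimes\chi_d,1)^{k_\alpha}\rangle$ equals, up to $O(q^{-cn})$, a polynomial in $n$ determined by the parity of $n$. It has degree $\sum_\alpha k_\alpha(k_\alpha-1)/2$ and positive leading coefficient.

{\rm(ii)} If $q\ge q_0(t)$, then all $t$ central values are non-zero for a positive proportion of the family.
\end{corollary}

As in \cite{MPPRW}, no single $q$ is shown to work for all moments. We do not compute $q_0$ or $c$.

Our starting point is the result of \cite{CFKRS1}, interpreted there through the dual pairs of Nonnenmacher and Zirnbauer, that a random matrix autocorrelation function is a character with rectangular highest weight (see also \cite{BG}). Taken over all matrix sizes, these representations form the coordinate ring of a Grassmannian. We let this ring act on the homology of the family, and show that the homology is supported where the monodromy of the $F_j$ fixes the Grassmannian. Bott's theorem then confines the low-degree homology to weights near the vertices of a box. These vertices are the terms of (\ref{main}).

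Several ideas are borrowed. The use of central elements in $H_0$ goes back to Ellenberg, Venkatesh and Westerland \cite{EVW}, and localization of modules over Hurwitz spaces to Landesman and Levy \cite{LL}. Comparing the chain algebra with a simpler quotient is in the spirit of \cite{MPPRW}. The weight estimate for local cohomology is of the kind used by Teleman \cite{Tel}. Sawin \cite{Saw} separated small from large representations to recover the recipe. Primes were reached by braid group homology in \cite{ES} (see also \cite{Ma}), and ratios were derived from twisted moments in \cite{BFK}.

Section 2 contains the random matrix input. Sections 3 and 4 treat the braid groups of the disc and of the punctured disc. Section 5 returns to $L$-functions.

\section{Dual groups: $GL(K)$, $Sp(2K)$ and $Spin(2K)$}

\subsection{Characteristic polynomials as characters}

Let $\dim V=N$. Give a vector of multidegree $(p_1,\dots,p_K)$ in $\Lambda(V\otimes\C^K)$ the weight $(p_j-N/2)_j$. These are the weights for an action of a double cover of $GL(K)$. If $V$ has a non-degenerate bilinear form, then $\Lambda(V\otimes\C^K)$ is the spin module of $V\otimes\C^{2K}$. The action then extends to $Sp(2K)$ if the form is alternating, and to $Spin(2K)$ if it is symmetric \cite{Howe}. It commutes with isometries and is compatible with orthogonal sums.

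Let $\Lambda[\nu]$ be the space of highest weight vectors of weight $\nu$. Let $D(w)$ be the Weyl denominator and $\rho$ half the sum of the positive roots. If $\Theta$ preserves the form, when there is one, Weyl's character formula gives
\begin{equation}\label{weyl}
D(w)\prod_jw_j^{-N/2}\det(1-w_j\Theta)=\sum_\nu\tr(-\Theta\mid\Lambda[\nu])\sum_{u\in\text{Weyl group}}\operatorname{sgn}(u)\,w^{u(\nu+\rho)}.
\end{equation}
A Haar average over $\Theta$ keeps only the invariants, and the formulae of \cite{CFKRS1} for $U(N)$ and $USp(N)$ are the characters of these. We need the corresponding statements about modules \cite{Howe}. For any vector space $E$:

(a) The $SL(V)$-invariants of $\Lambda(V\otimes E)$ are the sum over $0\le p\le\dim E$ of the irreducible $GL(E)$-modules with highest weight $(N^p)$. On the $p$-th piece $GL(V)$ acts by $\det^p$.

(b) If $V$ is symplectic, the $Sp(V)$-invariants form a single piece, the irreducible $Sp(E\oplus E^*)$-module with highest weight $(N/2,\dots,N/2)$.

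\subsection{Grassmannians}

The following data are fixed until the end of Section 4. Let $F_1,\dots,F_k$ be irreducible complex representations of a group $\pi$, of dimensions $m_j$, any two being equal or non-isomorphic. If $r=2$, we assume also that unequal ones are not dual. Put $E=\bigoplus_jF_j$.

The \emph{dual group} $\G$ has one factor for each distinct $F$. If $F$ occurs $K$ times, the factor is $Sp(2K)$ when $r=2$ and $F$ is orthogonal, $Spin(2K)$ when $r=2$ and $F$ is symplectic, and the cover of $GL(K)$ otherwise. We add one more factor of the last kind, with $K=1$, index $j=0$ and $m_0=1$. It will detect primes.

Put $b=4r$. Let $U$ be a space of dimension $b$, symplectic if $r=2$. Let $G_a$ be $Sp(U^a)$ if $r=2$ and $SL(U^a)$ otherwise, and let $\Inv_a$ be the $G_a$-invariants of $\Lambda(U^a\otimes E)$. Consider the equivariant projection
\[
\operatorname{pr}:\Inv_1^{\otimes a}\to\Inv_a.
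\]
It kills products of pieces with unequal $p$, since $GL(U)^a$ acts on these by a character which is not a power of the determinant. On a product of equal pieces it is non-zero on the power of an extreme vector. By (a) and (b) it is therefore the projection onto the Cartan component, and it is surjective.

The group $\G$ acts on
\[
W=\Lambda(U\otimes E\oplus\C^b),
\]
the summand $\C^b$ having index $0$. The weights lie in the box $|\kappa_j|\le bm_j/2$, $0\le j\le k$. A subset $J\subset\{0,\dots,k\}$ labels the vertex whose positive coordinates are those in $J$. The weight space at a vertex is a line.

Fix a power $\xi$ of $-\zeta$, and put $\xi_0=-1$ and $\xi_j=(-\zeta)^{m_j}$ for $j\ge1$. Call the vertex $J$ \emph{admissible} if $\xi\prod_{j\in J}\xi_j=1$. We assume that there is one. The Weyl group permutes the admissible vertices.

Let $Z\subset W$ be the sum of those pieces $\Inv_1^{(p)}\otimes\Lambda^{ib}(\C^b)$, $i\in\{0,1\}$, for which $\xi(-\zeta)^p(-1)^i=1$. When $r=2$ the index $p$ is absent. Elements of $Z$ have even degree, and their degree in $U\otimes E$ is divisible by $r$.

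Put $S=\operatorname{Sym}Z$. Let $X\subset\mathbb P(Z^*)$ be the disjoint union of the orbits of extreme lines in the duals of the pieces. Each is a Grassmannian of subspaces of $E^*$ or, if $r=2$, the Lagrangian Grassmannian of $E\oplus E^*$. The ideal of $X$ is spanned by the products involving two different pieces and by the kernels of the Cartan projections.

Let $Y\subset X$ be the set of points fixed by $\pi$, and let $\mathfrak a\subset S$ be its ideal. Define
\[
\mathcal O(a)=\bigcup_{\omega\text{ admissible}}\{\kappa:\ \kappa_j\omega_j\ge a\omega_j^2\text{ for all }j\},
\]
the union of the outward orthants at the points $a\omega$.

\begin{lemma}\label{bott}
For $a\ge1$, every highest weight of $\G$ in the local cohomology $H^*_{\mathfrak a}(S)_a$ lies within $2|\rho|$ of $\mathcal O(a)$.
\end{lemma}

To prove this we first describe $Y$. By Schur's lemma, a $\pi$-stable subspace is a sum of spaces $F\otimes L$, with $L$ a subspace of the multiplicity space of $F$. When $r=2$ the Lagrangian condition says that $L\subset\C^{2K}$ is maximal isotropic for self-dual $F$, and that otherwise $F$ and $F^*$ carry $L$ and $L^\perp$. So $Y$ is a finite disjoint union of projective $\G$-orbits. Each contains a coordinate subspace, that is, the point dual to the weight line of an admissible vertex $\omega$.

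In positive degrees $H^*_{\mathfrak a}(S)_a=H^*_Y(\mathbb P(Z^*),O(a))$. On each component of $Y$, with normal bundle $\mathcal N$, the local cohomology sheaf has an exhaustive filtration with quotients $\det\mathcal N\otimes\operatorname{Sym}^l\mathcal N(a)$, $l\ge0$.

At the point just described, $O(1)$ has weight $\omega$. The tangent weights of $\mathbb P(Z^*)$ have the form $\omega-\mu$, where $\mu$ is a weight of $Z$. Since $\mu$ lies in the box, $(\omega_j-\mu_j)\omega_j\ge0$. Hence every fibre weight $\kappa$ of these bundles lies in $\mathcal O(a)$. Bott's theorem \cite{Bott} says that, for a highest weight $\nu$ in the cohomology of a homogeneous bundle, $\nu+\rho$ is Weyl conjugate to $\kappa+\rho'$, where $\kappa$ is a fibre weight and $\rho'$ is a Weyl conjugate of $\rho$. This proves Lemma \ref{bott}.

\section{Braid group of the disc}

Let $\Sigma$ be a finite subset of the open unit disc and take $\pi=\pi_1(\mathbb P^1\setminus\Sigma)$. The $F_j$ are then local systems, constant on $|z|\ge1$. For a finite set $x\subset\C\setminus\Sigma$, let $L_x$ be the rank one system whose monodromy about $\infty$ and about each point of $x$ is a fixed primitive $r$-th root of unity. Its monodromies about the points of $\Sigma$ are prescribed $r$-th roots of unity. We trivialize $L_x$ near $-\infty$ on the real axis, and put
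\[
V_j(x)=H^1(\mathbb P^1,j_*(F_j\otimes L_x))\quad(j\ge1),\qquad V_0(x)=\C^x.
\]

Let $x_0$ consist of $n_0\ge1$ points in the unit disc, with $n_0$ in the class modulo $r$ for which $L_{x_0}$ exists. Form $x_a$ by adding $a$ \emph{blocks}, the $i$-th consisting of $b$ points on the interval $(i,i+1)$. Put
\[
\Gamma_a=\pi_1(\Conf_{n_0+ab}(\C\setminus\Sigma),x_a).
\]
It contains the braid group $B_{ab}$ of a thin neighbourhood of $(1,a+1)$. In the same way $\Gamma_a\times B_{a'b}\subset\Gamma_{a+a'}$.

The circles $|z|=i$ carry a non-trivial scalar monodromy, so they have no cohomology. The Mayer--Vietoris sequence gives
\begin{equation}\label{split}
V_j(x_a)=V_j(x_0)\oplus(U\otimes F_j)^a\qquad(j\ge1),
\end{equation}
where $U$ is the $b$-dimensional cohomology of $L_x$ on one annulus. When $r=2$ and $F_j$ is self-dual, the sum is orthogonal for the cup product, and $U\otimes F_j$ has the product form. The group $\Gamma_a\times B_{a'b}$ acts block-diagonally, the second factor through the Burau representation $U^{a'}$. A half twist has determinant $-\zeta$ on $U^{a'}$, for a suitable choice of $\zeta$. It therefore has determinant $\xi_j$ on $V_j$.

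A character $\psi$ of $\Gamma_a$ is determined by its value on a half twist and its values on loops about the points of $\Sigma$. We take the former to be $\xi$ and the latter to be arbitrary, and use the same values for all $a$. Note that $\xi^b=1$. Our coefficient module is
\[
\mathcal W_a=\Lambda\Big(\bigoplus_{j=0}^kV_j(x_a)\Big)\otimes\psi=\mathcal W_0\otimes W^{\otimes a}.
\]
The action of $\G$ commutes with that of $\Gamma_a$. By construction $Z\subset W$ is fixed by $B_b$.

The shuffle product of bar complexes makes
\[
\mathsf A=\bigoplus_aC_*(B_{ab};W^{\otimes a})
\]
an associative differential graded algebra, and makes $\mathsf M=\bigoplus_aC_*(\Gamma_a;\mathcal W_a)$ a right $\mathsf A$-module. Both are $\G$-equivariant. Here and below the action on $W^{\otimes a}$ includes $\psi$. We call $a$ the degree, and put $\mathsf R=H_0(\mathsf A)$.

\subsection{Moving a block}

Let $\Delta$ be a disc containing $a'$ consecutive blocks and no other marked point. The system $F_j\otimes L_x$ is constant on $\partial\Delta$. The Mayer--Vietoris sequence for $\partial\Delta$ gives a decreasing filtration of $V_j(x)$ whose quotients, in \emph{levels} $1,0,-1$, are
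\begin{equation}\label{levels}
H^0(\partial\Delta),\qquad \ker\big(H^1(\Delta)\to H^1(\partial\Delta)\big)\oplus V_j(x\setminus\Delta),\qquad H^1(\partial\Delta).
\end{equation}
It is induced by a filtration of $U^{a'}$ with one-dimensional quotients in levels $\pm1$. The other summands of (\ref{split}) have level $0$ and map isomorphically to $V_j(x\setminus\Delta)$. We put $V_0$ in level $0$.

Let $\tau$ be the full twist of $\Delta$, so that $\psi(\tau)=1$. By the Picard--Lefschetz formula, $\tau-1$ has square zero on $V_j$ and identifies level $-1$ with level $1$. The induced filtration of the exterior algebra is thus the weight filtration of $\log\tau$. Consequently
\begin{equation}\label{pos}
\text{the vectors of positive level in }W^{\otimes a'}\text{ lie in the image of }\tau-1.
\end{equation}
Elements of $\Inv_{a'}$ have level at least $0$, because they are fixed by a torus of $G_{a'}$ which splits the filtration.

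\begin{lemma}\label{move}
Carry one block rigidly along a path which avoids $\Sigma$ and the other points. Let $\gamma$ be the parallel transport of $E$ along the path, and $\lambda$ that of $\psi$. For $z\in Z$, the motion takes $m\otimes z$ to $\lambda\,m\otimes\gamma z$ modulo vectors of positive level.

Moreover, let $G$ be a group and $\mathcal W$ a $G$-module. Two $G$-maps $\mathcal W\to\mathcal W\otimes W$ which agree modulo positive level induce the same map $H_*(G;\mathcal W)\to H_*(G\times\langle\tau\rangle;\mathcal W\otimes W)$.
\end{lemma}

For the first statement, the motion preserves the filtration (\ref{levels}). It acts trivially on $V_j(x\setminus\Delta)$, because the other points stay still. The remaining quotients depend only on the local system on $\Delta$, so on them it acts by $\gamma$ times an $r$-th root of unity coming from $L_x$. This root of unity acts trivially on $Z$.

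For the second statement, choose a linear right inverse of $\tau-1$ on the positive levels of $W$, using (\ref{pos}). The difference of the two maps is then $\tau-1$ composed with a $G$-map. The central element $\tau$ acts trivially on the homology of $G\times\langle\tau\rangle$. This proves Lemma \ref{move}.

Now carry the first of $a+1$ blocks past the others, and slide all the blocks back to their standard positions. This braid conjugates one standard copy of $B_{ab}$ in $B_{(a+1)b}$ into the other. Here $\gamma=1$, $\lambda=\xi^{ab^2}=1$, and $z$ has even exterior degree. Lemma \ref{move} shows that left and right multiplication by $z$ agree on homology. Thus
\begin{equation}\label{central}
Z\text{ is central in }H_*(\mathsf A).
\end{equation}
In particular $\mathsf R$ is an $S$-algebra and $H_*(\mathsf M)$ is an $S$-module.

\subsection{The ring $\mathsf R$}

Take $\Delta$ to contain all $a$ blocks. Let $v$ span level $1$ of $U^a$, and let $\phi$ be a functional whose kernel $U^{a,0}$ consists of the vectors of level at least $0$. A circle about all the blocks is homologous to the sum of circles about each. So $v=\sum v_i$ and $\phi=\sum\phi_i$, where $v_i,\phi_i$ are the corresponding non-zero objects for the $i$-th block. When $r=2$ we may take $\phi=\langle\cdot,v\rangle$. Let $P_a\subset G_a$ be the subgroup fixing $v$ and $\phi$. It is connected.

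We use the following fact. If $n\ge2r+1$ and $r\nmid n$, the Zariski closure of $B_n$ in the reduced Burau representation at a primitive $r$-th root of unity contains $Sp_{n-1}$ if $r=2$, and $SL_{n-1}$ if $r\ge3$. It follows from Borel's density theorem and the arithmeticity of the image, which is due to A'Campo \cite{AC} for $r=2$ and to Venkataramana \cite{Ven} for $r\ge3$.

\begin{lemma}\label{dense}
The Zariski closure in $GL(U^a)$ of any subgroup of finite index in $B_{ab}$ contains $P_a$.
\end{lemma}

To see this, recall that $U^{a,0}$ has a basis $f_1,\dots,f_{ab-1}$ given by the arcs joining consecutive points. The braid group on the first $ab-1$ points acts on $V'=\langle f_1,\dots,f_{ab-2}\rangle$ by the reduced Burau representation, and trivially on a complement. So the closure contains a Levi subgroup of $P_a$, namely $Sp(V')$ or $SL(V')$. The last $ab-1$ points give a second Levi subgroup. Its only invariant hyperplane in $U^{a,0}$ is $\langle f_2,\dots,f_{ab-1}\rangle\ne V'$.

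Modulo its centre, the nilradical of $\operatorname{Lie}P_a$ is the irreducible module $V'^*$ if $r=2$. Otherwise it is the sum of the inequivalent irreducible modules $V'^*$ and $V'$. If the Lie algebra of the closure omitted $V'^*=\operatorname{Hom}(V',\C v)$, its intersection with $\operatorname{Lie}P_a$ would preserve $V'$. The second Levi subgroup does not. The same argument for the dual local system supplies the other summand, and brackets supply the centre. This proves Lemma \ref{dense}.

\begin{lemma}\label{finite}
The ring $\mathsf R$ is a finitely generated $S$-module, annihilated by the ideal of $X$.
\end{lemma}

Apply Lemma \ref{dense} to the pure braids in the kernel of $\psi$. It shows that $\mathsf R_a$ is a quotient of $\Lambda(U^a\otimes E)_{P_a}\otimes\Lambda(\C^{ab})$. We make two observations about the first factor.

First, \emph{each $z\in\Inv_1^{\otimes a}$ has the same class as $\operatorname{pr}z$.} Let $h(t)$ be a one-parameter subgroup of $G_1$ which splits the filtration of $U$, acting diagonally on $U^a$. It scales $v$ and $\phi$, so it normalizes $P_a$. Together they generate a group containing a maximal unipotent subgroup of $G_a$ and the highest coroot $\operatorname{diag}(t,1,\dots,1,t^{-1})$. A vector fixed by both of these is $G_a$-invariant. Hence the $h$-invariant component $f_0$ of a $P_a$-invariant functional $f$ is $G_a$-invariant. Since $z-\operatorname{pr}z$ is fixed by $h$, we get $f(z-\operatorname{pr}z)=f_0(z-\operatorname{pr}z)=0$.

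Second, \emph{$\mathsf R_a$ is spanned by $W\otimes\Inv_{a-1}\otimes\Lambda(\C^{(a-1)b})$.} Write $U^a=U\oplus U^{a-1}$, $v=v_1+v'$ and $\phi=\phi_1+\phi'$. Choose $\alpha\in U^*$ and $e\in U$ with $\alpha(v_1)=\phi_1(e)=1$, taking $\alpha=\langle e,\cdot\rangle$ if $r=2$. Define
\[
u(x)=x+\alpha(x)v'-\phi'(x)e.
\]
Then $u\in G_a$, $uv_1=v$, and $\phi u$ vanishes on $U^{a-1}$. So $uG_{a-1}u^{-1}\subset P_a$, and the $P_a$-coinvariants are spanned by $u(\Lambda(U\otimes E)\otimes\Inv_{a-1})$. For the filtration defined by the last $a-1$ blocks, $u-1$ raises the level. By (\ref{pos}), $u$ may therefore be omitted in $\mathsf R_a$.

The braid group acts on each piece of $\Inv_a$ by a character. Also $\Lambda^i(\C^n)$ is the sum of the $i$-th and $(i-1)$-th exterior powers of the standard representation of $S_n$, and these are irreducible. So it has a one-dimensional quotient only for $i\in\{0,1,n-1,n\}$.

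With the first observation, this shows that products from different pieces of $Z$ vanish in $\mathsf R$, and that other products depend only on their Cartan components. Hence the ideal of $X$ acts as zero.

In the second observation, the surviving part of $\Lambda(\C^{(a-1)b})$ is represented by monomials which are either empty on all of the last $a-2$ blocks or full on all of them. The first observation replaces $\Inv_{a-1}$ by $\Inv_1^{\otimes(a-1)}$. Each of the last $a-2$ blocks then carries an eigenvector of $B_b$, and contributes zero unless this lies in $Z$. Thus $\mathsf R_a=\mathsf R_2Z^{a-2}$ for $a\ge2$, which proves Lemma \ref{finite}.

\section{Braid group of the punctured disc}

Put $n_*=\sum_{j=0}^k\dim V_j(x_0)$. In this section $C$ denotes constants depending only on $r$ and $m_1,\dots,m_k$. Note that $Z$, $\mathsf A$ and $\G$ range over finitely many possibilities once these are given. We prove the following.

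\begin{theorem}\label{vanish}
Every highest weight of $\G$ in $H_i(\Gamma_a;\mathcal W_a)$ lies within $C(i+1+n_*)$ of an admissible vertex of the box $|\kappa_j|\le\frac12\dim V_j(x_a)$.
\end{theorem}

\subsection{Support}

\begin{lemma}\label{support}
Every element of $H_*(\mathsf M)$ is annihilated by a power of $\mathfrak a$.
\end{lemma}

To prove this, fix $s\in\Sigma$. Draw a slit $\sigma$ from $s$ to $\infty$, radial outside the unit disc and missing the blocks and the rest of $\Sigma$. Let $\gamma_s$ be the monodromy of $E$ round the slit. Let $\mathcal C$ be the space of configurations of $n_0+ab$ points in $\{|z|<a+1\}\setminus\Sigma$.

Let $\mathcal C_p$ be the stratum with exactly $p$ points on $\sigma$. It has codimension $p$ and trivial normal bundle. The union $\mathcal C_{\le p}$ is open, and with coefficients in $\mathcal W_a$ the Thom isomorphism gives
\[
H_i(\mathcal C_{\le p},\mathcal C_{\le p-1})=H_{i-p}(\mathcal C_p).
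\]

Let $\iota_\pm$ add a block in the annulus $a+1<|z|<a+2$, immediately to one side or the other of $\sigma$. On coefficients use $m\mapsto m\otimes z$, transporting $z$ along the annulus from the standard position to $\iota_-$, and then across $\sigma$ to $\iota_+$. Both maps $\iota_\pm(z)$ preserve the strata and their normal bundles. Both induce multiplication by $z$ on $H_*(\mathcal C)$.

There is also a homotopy from $\iota_+$ to $\iota_-$ inside each stratum. First push the points not on $\sigma$ away from it. Then carry the new block down one side of $\sigma$, round $s$, and up the other side. By Lemma \ref{move},
\[
\iota_+(z)=\iota_-(\lambda_s\gamma_sz)\quad\text{on }H_*(\mathcal C_p).
\]
Here $\lambda_s$ is the value of $\psi$ on the complete circuit. It is independent of $a$ and $p$, because the points on the slit contribute $\xi^{\pm2bp}=1$.

So $\iota_+(z)-\iota_-(\lambda_s\gamma_sz)$ is zero on the relative groups above. Multiplication by $z-\lambda_s\gamma_sz$ therefore takes classes coming from $\mathcal C_{\le p}$ to classes coming from the corresponding space with $p-1$ in place of $p$. Every class in $H_i$ comes from $\mathcal C_{\le i}$. Hence
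\[
(z-\lambda_s\gamma_sz)^{i+1}H_i(\mathsf M)=0\qquad(z\in Z).
\]
We may choose the slits so that the $\gamma_s$ generate the monodromy group. A point of $X$ at which all these linear forms vanish then lies in $Y$. Lemma \ref{finite} and the Nullstellensatz complete the proof.

\subsection{Connectivity}

\begin{lemma}\label{conn}
If $i<a$, then $\Tor_i^{\mathsf A}(\mathsf M,\C)_a=0$ and $\Tor_i^{\mathsf A}(\C,\C)_a=0$.
\end{lemma}

Arrange that the points of $\Sigma$ have distinct imaginary parts, and cut the plane along the horizontal rays running left from them. Choose a piecewise linear homeomorphism of the cut plane with $(0,\infty)\times\mathbb R$. We may require its first coordinate $f$ to extend continuously by $0$ to the cuts, and to equal $\operatorname{Re}z$ for $\operatorname{Re}z\ge1$.

For a configuration, write the values of $f$ as $f_{(1)}\ge f_{(2)}\ge\cdots$. For $1\le l\le a$ let $O_l$ be the open set on which $f_{(lb)}>f_{(lb+1)}$. An intersection of $p$ of these sets is homotopy equivalent to a product of configuration spaces, one for a punctured disc and $p$ for strips. It is aspherical, with fundamental group
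\[
\Gamma_{a_0}\times B_{a_1b}\times\dots\times B_{a_pb}.
\]
The degree $a$ part of the reduced bar complex for $\mathsf M\otimes^L_{\mathsf A}\C$ is thus equivalent to the Mayer--Vietoris complex of these sets. It computes the homology of the configuration space relative to $\bigcup O_l$.

Outside $\bigcup O_l$ there are $a$ disjoint pairs of points with equal values of $f$. This locus has codimension at least $a$, so the relative homology vanishes for $i<a$. For $\Tor^{\mathsf A}(\C,\C)$ use $f=\operatorname{Re}z$ on the plane. There are now $a-1$ sets $O_l$, and the bar complex is shifted by one. This proves Lemma \ref{conn}.

\subsection{Proof of Theorem \ref{vanish}}

\begin{lemma}\label{tor}
We have $\Tor_i^{\mathsf A}(\C,\mathsf R)_a=0$ for $a>i+C$. Every highest weight in $\Tor_i^{\mathsf A}(\mathsf M,\mathsf R)_a$ lies within $C(i+1+n_*)$ of $\mathcal O(a)$.
\end{lemma}

Let $(\mathsf N,\mathfrak b)$ be $(\C,S_+)$ or $(\mathsf M,\mathfrak a)$. Let $\mathsf K$ be the bar complex for $\mathsf N\otimes^L_{\mathsf A}\mathsf R$. It is a complex of graded $\G$-equivariant $S$-modules, through the action on $\mathsf R$. There is a first quadrant spectral sequence
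\[
\Tor^{H_*(\mathsf A)}(H_*(\mathsf N),\mathsf R)\Longrightarrow H_*(\mathsf K).
\]
By (\ref{central}), the action of $S$ on the left side may be computed on $H_*(\mathsf N)$. So $H_*(\mathsf K)$ is $\mathfrak b$-power torsion; for $\mathsf M$ this uses Lemma \ref{support}.

Let $\Phi_e$ be the equivariant minimal free resolution of $S/\mathfrak b^e$, which has length at most $\dim Z$. The functor $\varinjlim_e\operatorname{Hom}_S(\Phi_e,-)$ is exact on complexes, commutes with direct limits, and computes local cohomology. Since $H_*(\mathsf K)$ is torsion, applying this functor to $\mathsf K$ does not change the homology.

Now filter $\mathsf K$ by the total degree $l$ of the factors other than $\mathsf R$. The quotients are $(\mathsf N\otimes^L_{\mathsf A}\C)_l\otimes\mathsf R$. So each irreducible constituent of $H_i(\mathsf K)_a$ occurs in some
\[
\Tor^{\mathsf A}_{i+t}(\mathsf N,\C)_l\otimes H^t_{\mathfrak b}(\mathsf R)_{a-l},\qquad t\le\dim Z.
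\]
Lemma \ref{conn} gives $l\le i+\dim Z$. By Lemma \ref{finite}, $\mathsf R$ has a finite equivariant free resolution over $S$. The constituent therefore occurs in $P\otimes H^*_{\mathfrak b}(S)_{a-l'}$, where $0\le l'\le i+C$ and the weights of $P$ have size at most $C(i+1+n_*)$.

For $\mathfrak b=S_+$ the local cohomology vanishes in positive degrees, which gives the first statement. For $\mathfrak b=\mathfrak a$ the second statement is trivial if $a\le l'$. Otherwise it follows from Lemma \ref{bott}, because each highest weight of a tensor product is a highest weight of one factor plus a weight of the other. This proves Lemma \ref{tor}.

It remains to remove the tensor product with $\mathsf R$. Let $\mathsf I$ be the kernel of $\mathsf A\to\mathsf R$. Let $\mathsf I^{(p)}$ be its $p$-fold derived tensor power over $\mathsf A$, with $\mathsf I^{(0)}=\mathsf A$. Since $H_0(\mathsf I)=0$, the complex $\mathsf I^{(p)}$ has no homology below dimension $p$.

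By Lemma \ref{tor} and the long exact sequence, $\Tor_h^{\mathsf A}(\C,\mathsf I)_l$ vanishes for $l>h+1+C$. It also vanishes for $h=0$. So it vanishes unless $l\le C_1h$, where $C_1=C+2$.

For any right module $\mathsf N$, filtering by the degree in $\mathsf N$ shows that the constituents of $\Tor_i^{\mathsf A}(\mathsf N,\mathsf I^{(p)})_a$ occur in the spaces
\begin{equation}\label{cells}
H_{i-h}(\mathsf N)_{a-l}\otimes\Tor_h^{\mathsf A}(\C,\mathsf I^{(p)})_l.
\end{equation}
Take $\mathsf N=\C\otimes^L_{\mathsf A}\mathsf I$ and use induction on $p$. This shows that the second factor of (\ref{cells}) vanishes unless $l\le C_1h$, for every $p$. Its weights are weights of $W^{\otimes l}$, so they have size at most $Ch$.

Finally consider the exact triangles
\[
\mathsf M\otimes^L_{\mathsf A}\mathsf I^{(p+1)}\to\mathsf M\otimes^L_{\mathsf A}\mathsf I^{(p)}\to(\mathsf M\otimes^L_{\mathsf A}\mathsf R)\otimes^L_{\mathsf A}\mathsf I^{(p)},\qquad 0\le p\le i.
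\]
For $p=i$ the first term has no $H_i$. So each constituent of $H_i(\mathsf M)_a$ occurs in (\ref{cells}) with $\mathsf N=\mathsf M\otimes^L_{\mathsf A}\mathsf R$ and some $h\le i$. By Lemma \ref{tor}, its highest weight $\nu$ is within $C(i+1+n_*)$ of the outward orthant at $a\omega$, for some admissible $\omega$. But $\nu$ is a weight of $\mathcal W_a$, so $|\nu_j|\le a|\omega_j|+n_*/2$. Hence $\nu$ is within $C(i+1+n_*)$ of $a\omega$, and Theorem \ref{vanish} follows.

\section{Comparison with $L$-functions}

We first normalize the numerator of $\mathcal R_d$. Apply (\ref{fe}) to the factors with $e_j=-1$. When $r=2$ we may apply it to any factors we choose. Twisting $F_j$ by a character of the constant field merely rotates $w_j$. We may therefore assume that all $e_j=1$, that geometrically isomorphic $F_j$ are equal, and that the assumptions of Section 2.2 hold geometrically. When $r=2$ we may also assume that geometrically self-dual $F_j$ are self-dual.

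The price is a weight $\varepsilon_{J_0}(d)^{-1}$ in the average, for a fixed set $J_0$. The terms of (\ref{main}) are relabelled by symmetric difference with $J_0$. With $\xi=\prod_{j\in J_0}\xi_j^{-1}$, a set $J$ is now admissible if $\xi\prod_{j\in J}\xi_j$ is $1$ for $\mathcal H_n$, or $\pm1$ for $\mathcal P_n$. These sets are the projections of the admissible vertices of Section 2.2, where for $\mathcal H_n$ only vertices with $0\notin J$ are used.

Let $D(w)$ be the Weyl denominator of $\G$, and write
\begin{equation}\label{coef}
D(w)\prod_{j=1}^kw_j^{-N_j/2}L(F_j\otimes\chi_d,w_j)=\sum_\kappa b_\kappa(d)\,w^\kappa.
\end{equation}
There are $O(n^k)$ terms. By (\ref{weyl}), $b_\kappa(d)$ is zero unless $\kappa$ is Weyl conjugate to some $\nu+\rho$. In that case it is $\pm$ the trace of Frobenius on $\Lambda[\nu]$.

Put $\delta=1/(24k)$. Call $\kappa$ \emph{near} if each of its coordinates is within $\delta n$ of those of an admissible vertex of the box $|\kappa_j|\le N_j/2$. Otherwise call it \emph{distant}.

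\subsection{Distant coefficients}

We use the standard comparison with characteristic zero. Lift a finite set of points of $\mathbb P^1$ to the Witt vectors. Tame local systems on the complement lift, and keep their geometric monodromy groups \cite[XIII]{SGA1}. The spaces $H^1(\mathbb P^1,j_*(F_j\otimes\chi_d))$ form a lisse sheaf on the configuration space, compatibly with base change \cite[4.7.1]{Katz1}.

The ordered configuration space has a relative normal crossings compactification. Lisse sheaves are tame along its boundary, since the generic characteristic is zero. So their compactly supported cohomology is the same in both characteristics (\cite[XIII]{SGA1}; compare \cite[\S7]{EVW}). Taking $S_n$-invariants gives the same conclusion for $\Conf_n$.

As a first consequence, $\varepsilon_J\varepsilon_{J_0}^{-1}$ is constant on the family when $J$ is admissible. Up to sign it is the trace function of a rank one sheaf on $\Conf_n(\mathbb U)$, on which a half twist acts by $\xi\prod_{j\in J}\xi_j$. If this value is $-1$, tensor with the sign of the permutation of the roots, which is constant on $\mathcal P_n$. The resulting sheaf is geometrically a product of tame sheaves pulled back by the functions $d(s)$, where $Q(s)=0$. It is therefore geometrically constant on the geometrically connected locus $d\equiv d_0\bmod Q$.

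\begin{lemma}\label{far}
There are $q_0$ and $c_1>0$, depending only on $r$ and the $m_j$, such that for $q\ge q_0$
\[
\langle\varepsilon_{J_0}^{-1}\chi_d(g)\,b_\kappa(d)\rangle\ll q^{-c_1n},
\]
uniformly for distant $\kappa$ and for monic $g$ prime to $Q$ with at most $n$ distinct roots.
\end{lemma}

To prove this, detect the congruence modulo $Q$ by Dirichlet characters, which are tame. Let $\sigma_d$ be the Frobenius permutation of the roots of $d$. Differentiating $\det(1-x\sigma_d)$ at $x=1$ gives
\[
n\,1_{d\text{ irreducible}}=\sum_p(-1)^{p-1}p\,\tr(\sigma_d\mid\Lambda^p\C^n).
\]
Put $\mathbb U'=\mathbb U\setminus\{g=0\}$. We must bound the sum over $\Conf_n(\mathbb U')(\Fq)$ of the trace on
\[
\mathcal V=\Lambda[\nu]\otimes\Lambda^p\C^n\otimes\psi.
\]
Here $\psi$ has rank one and takes the value $\xi$ on a half twist, and $p=0$ in the case of $\mathcal H_n$. The sheaf $\mathcal V$ is pure of weight $0$.

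Work over $\C$. By transfer, the homology of $\mathcal V$ is a summand of its homology on the cover where one root is marked. This cover fibres over $\mathbb U'$, with fibre $\Conf_{n-1}(\mathbb U'\setminus\{\text{root}\})$. Move the marked root to $\infty$. The fibre is then the space of Section 3, with $n-1=n_0+ab$ and $1\le n_0\le b$. The set $\Sigma$ consists of the roots of $Qg$ and the old point at infinity.

Two small adjustments are needed. First, $\Lambda^p\C^n$ restricts to $\Lambda^p\C^{n-1}\oplus\Lambda^{p-1}\C^{n-1}$. Second, $L_x$ is now trivialized at a different point. This twists each $V_j$, $j\ge1$, by one character of order dividing $r$ which is trivial on half twists. As $\Lambda[\nu]$ lies in a single exterior degree, this only changes $\psi$ and leaves $\xi$ alone.

The $F_j$ are unramified at the roots of $g$, so $n_*$ is bounded independently of $n$ and $g$. Theorem \ref{vanish} and the Serre spectral sequence now give, for distant $\kappa$ and large $n$,
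\[
H_i(\Conf_n(\mathbb U');\mathcal V)=0\qquad\text{for }i<\delta n/(2C).
\]

The configuration space of a plane with $s$ punctures is a union of at most $4^{n+s}$ open cells, indexed by the order type of the real and imaginary parts. Also $\operatorname{rank}\mathcal V\le2^{n+\sum N_j}$. So the total Betti number is $O(C_2^n)$, where $C_2$ depends only on the $m_j$.

By duality $H_i$ has the dimension of $H_c^{2n-i}$. On the latter the Frobenius eigenvalues have modulus at most $q^{n-i/2}$ \cite{Del}. The trace formula bounds our sum by $O(C_2^nq^{n-\delta n/(4C)})$. Both families have $\gg q^n/n$ members. The lemma follows with $c_1=\delta/(8C)$ and $q_0$ large.

\subsection{Near coefficients}\label{near}

For monic $f_1,f_2$ prime to $Q$ we have
\begin{equation}\label{diag}
\langle\chi_d(f_1)\overline{\chi_d}(f_2)\rangle=1_{f_1f_2^{r-1}\text{ is an }r\text{-th power}}\prod_{P\mid f_1f_2}(1-\theta_P)+O(q^{\deg f_1f_2-n/3}).
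\end{equation}
Indeed, after detecting the congruence we are summing a Dirichlet character $\eta$ modulo $Qf_1f_2$. It is principal only in the case indicated, and then only for the trivial character modulo $Q$. For $\mathcal P_n$, apply Weil's bound.

For $\mathcal H_n$, move the contour for the generating function $L(u,\eta)/L(u^2,\eta^2)$ to $|u|=q^{-2/3}$. On this circle $1/L(u^2,\eta^2)$ is bounded. If $\eta$ is non-principal, $L(u,\eta)$ is a polynomial of degree less than $\deg Qf_1f_2$ whose $i$-th coefficient is at most $q^i$. If $\eta$ is principal, the pole at $u=1/q$ gives the main term. By multiplicativity, the main terms of (\ref{diag}) sum to the Euler product (\ref{euler}).

We next continue $A_J$. Put $x_j=1/w_j$ for $j\in J$ and $x_j=w_j$ otherwise. The factor at $P\nmid Q$ has no linear term in the variables $(x_j/\sqrt q)^{\deg P}$ and $(y_l/\sqrt q)^{\deg P}$. Up to sign and the factor $1-\theta_P$, its quadratic terms are Frobenius traces on the following sheaves:
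\begin{itemize}
\item the tensor product of two factors whose characters are mutually inverse;
\item when $r=2$, the symmetric square of a factor in the numerator, and the exterior square of a factor in the denominator.
\end{itemize}
The sign is negative only for a product of one numerator and one denominator factor.

So $A_J$ is a product of the $L$-functions of these sheaves on $\mathbb U$, or their reciprocals, and a function holomorphic for $|x_j|,|y_l|<q^{1/6}$. By \cite{Del} these $L$-functions have no zeros in that region. Their poles come from geometric invariants.

The resulting poles in $x$ are $(1-x_ix_j)^{-1}$ for dual pairs $i<j$, and $(1-x_j^2)^{-1}$ when $r=2$ and $F_j$ is orthogonal. Each corresponds to a root of $\G$. Write $D(w)$ as a monomial times a polynomial $D_J(x)$. Then $D_JA_J$ is holomorphic for $|x_j|<q^{1/6}$ and $|y_l|<1$. It is $O(n^{O(1)})$ for $|x_j|\le q^{1/7}$ and $|y_l|\le e^{-1/n}$.

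It follows that $\mathcal M_n$ has at most simple poles along the zeros of $D$. These poles cancel. Indeed, $\mathcal M_n$ is symmetric in variables belonging to equal representations. If $r=2$ and $F_j$ is self-dual, it also satisfies
\[
\mathcal M_n(w)=\varepsilon_jw_j^{N_j}\mathcal M_n(\dots,1/w_j,\dots),
\]
where $\varepsilon_j=\pm1$. If $F_j$ is orthogonal, then $\varepsilon_j=1$ and $N_j$ is even. So each reflection in the Weyl group preserves $\mathcal M_n$, up to a factor which equals $1$ on its fixed hypersurface. The residue there is its own negative. This proves the holomorphy in Theorem \ref{thm}.

Now put $c=\min(c_1/3,\delta/8)$, and fix a monomial in $y$ of degree at most $cn$. Its coefficient in the reciprocal of the denominator of $\mathcal R_d$ has the form $\sum_g\beta(g)\chi_d(g)$. Here each $g$ is prime to $Q$ and has at most $cn$ distinct roots. The $\beta(g)$ are constant on the family, and $\sum|\beta(g)|\ll q^{cn}$.

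Multiply (\ref{coef}) by this coefficient and by $\varepsilon_{J_0}^{-1}$, and average, with $|\log|w_j||\le2/n$. By Lemma \ref{far}, the distant $\kappa$ contribute $O(n^kq^{-2cn})$.

For $\kappa$ near the vertex $J$, apply (\ref{fe}) to the factors with $j\in J$. The root numbers give the constant $\varepsilon_J\varepsilon_{J_0}^{-1}$. The coefficients in question become Taylor coefficients in $x$, of degree at most $\delta n+O(1)$ in each variable, of $D_J(x)$ times a product of Dirichlet series. The total degree in $x$ and $y$ is at most $n/12+O(1)$.

By (\ref{diag}), their averages are the corresponding coefficients of $D_JA_J$, with error $O(q^{-n/6})$. Cauchy's estimate on $|x_j|=q^{1/7}$ shows that the omitted part of the Taylor series of $D_JA_J$ is $O(n^{O(1)}q^{-\delta n/7})$. Hence $D(w)$ times the error in Theorem \ref{thm}(i) is $O(n^{O(1)}q^{-8cn/7})$.

To divide by $D$, restrict to the disc $z\mapsto(w_je^{jz/k})_j$. On it $D$ is a product of boundedly many factors $2\sinh(\alpha+\beta z)$, each with a fixed $\beta\ne0$. So $|D|\gg n^{-O(1)}$ on some circle $|z|=R\le1/n$. The maximum principle completes the proof of (i).

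For (ii) we need pointwise bounds. The trace formula gives $|\tr\Theta_d^i|\ll\min(n,q^{i/2})$. So $\log L(F\otimes\chi_d,y)=o(n)$, uniformly in $d$ and on each disc $|y|\le y_1<1$. For $|z|=1$ we have $|1-z|\le y_1^{-1/2}|1-y_1z|$. Letting $y_1\to1$ shows that $|L|\le e^{o(n)}$ on $|w|=1$, and hence on $|w|\le e^{1/n}$.

Thus both $\mathcal R_d$ and $\mathcal M_n$ are at most $e^{o(n)}$ on $|y_l|\le y_0^{1/2}$. On $|y_l|\le y_0$, their terms of degree greater than $cn$ are therefore $O(y_0^{cn/3})$. The other terms are covered by (i). This proves Theorem \ref{thm}.

\subsection{Elliptic curves}

We finish by proving Corollary \ref{cor}. By the isogeny theorem, the representations attached to the $\mathcal E_\alpha$ are geometrically non-isomorphic. Section \ref{near} then gives
\begin{equation}\label{ell}
A(w;y)=\mathcal A(w;y)\prod_\alpha\frac{\prod_{i,l}(1-w_iy_l)}{\prod_{i<j}(1-w_iw_j)\prod_{l\le l'}(1-y_ly_{l'})},
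\end{equation}
where the inner indices run over the variables belonging to $\mathcal E_\alpha$. The function $\mathcal A$ is holomorphic for $|w_j|,|y_l|<q^{1/6}$, and depends on $n$ only through its parity.

For (i) there are no denominators, and (\ref{main}) is the combinatorial sum of \cite[\S4.2]{CFKRS1} with the factor $\mathcal A$ inserted. Apply the contour integral lemma of \cite[\S3]{CFKRS1} to each group of variables. It expresses $\mathcal M_n(1)$ as a polynomial in the degrees $N_\alpha=2n+O(1)$. Its top term is $\mathcal A(1)$ times the top term for $\prod SO(N_\alpha)$, and so by \cite{KS} equals
\[
\mathcal A(1)\prod_\alpha\Big(2^{k_\alpha}N_\alpha^{k_\alpha(k_\alpha-1)/2}\prod_{j=0}^{k_\alpha-1}\frac{j!}{(2j)!}\Big).
\]
The Euler factors in $\mathcal A(1)$ are positive. The $L$-functions extracted from it, with their poles removed, are real and non-zero on the segment from $0$ to the point of evaluation. Hence $\mathcal A(1)>0$.

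For (ii), take a smooth real function $\varphi$ supported in $|x|\le c/(2t)$, with $\varphi(0)=1$. Define
\[
\mathcal Z_d=\prod_\alpha\Big(L(\mathcal E_\alpha\otimes\chi_d,1)\sum_{p\ge0}\varphi(p/n)\,[y^p]\,L(\mathcal E_\alpha\otimes\chi_d,y)^{-1}\Big),
\]
which is real. Write $\varphi(x)=\int\widehat\varphi(s)e^{-(1+is)x}\,ds$, with $\widehat\varphi$ rapidly decreasing.

By Theorem \ref{thm}(i), $\langle\mathcal Z_d\rangle$ and $\langle\mathcal Z_d^2\rangle$ are, up to $o(1)$, the integrals of $\mathcal M_n(1;y)$ against $\prod\widehat\varphi(s_l)$, where $y_l=e^{-(1+is_l)/n}$. Each curve occurs once, respectively twice, in both the numerator and the denominator.

In the first case $A(y;y)=1$, so $\mathcal A(1;1)=1$. By (\ref{ell}),
\[
\mathcal M_n(1;y)=2^t\mathcal A(1;y)\prod_\alpha(1+y_\alpha)^{-1}.
\]
This is $O(\prod(1+|s_l|))$ and tends to $1$ pointwise. So $\langle\mathcal Z_d\rangle\to1$.

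In the second case, bound $\mathcal M_n(1;y)$ by its maximum on the torus where the two variables of each curve satisfy $|\log w_1|=1/(2n)$ and $|\log w_2|=1/n$. In each term of (\ref{main}), a curve contributes four denominators, each $\gg1/n$, and four numerators, each $\ll(1+|s_l|)/n$. So $\mathcal M_n(1;y)\ll\prod(1+|s_l|)^2$, and $\langle\mathcal Z_d^2\rangle\ll1$. By the Cauchy--Schwarz inequality, $\mathcal Z_d\ne0$ for a positive proportion of the family. This proves Corollary \ref{cor}.

\end{document}
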